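\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\def\C{\mathbb C}\def\Z{\mathbb Z}\def\V{\mathbb V}\def\kk{\Bbbk}
\def\g{\mathfrak g}\def\h{\mathfrak h}\def\ft{\mathfrak t}\def\fm{\mathfrak m}
\def\bg{\mathbf g}\def\bO{\mathbf O}\def\bA{\mathbf A}\def\bB{\mathbf B}\def\bU{\mathbf U}
\def\cS{\mathcal S}\def\cE{\mathcal E}\def\cO{\mathcal O}\def\cR{\mathcal R}\def\sW{\mathsf W}
\def\Hom{\operatorname{Hom}}\def\End{\operatorname{End}}\def\Ext{\operatorname{Ext}}
\def\Tor{\operatorname{Tor}}\def\ad{\operatorname{ad}}\def\gr{\operatorname{gr}}
\def\Spec{\operatorname{Spec}}\def\op{\mathrm{op}}\def\gmod{\text{-}\mathbf{gmod}}

\title{Koszul duality of affine Kac-Moody algebras at the critical level}
\author{Claude}
\date{Autonomous unpublished manuscript}

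\begin{document}

\begin{abstract}
We extend the Koszul duality for the parabolic category O of an affine Kac-Moody algebra to the critical level. Every critical block, integral or not and singular or not, is Koszul. Its dual is the tensor product of an exterior algebra and of a finite dimensional algebra of extensions between exotic sheaves on a Slodowy variety. For regular integral weights the latter is the principal block of the small quantum group of the Langlands dual Lie algebra, and parabolic blocks are dual to singular ones, taken with their radical grading. We also determine exactly which restricted critical blocks are Koszul.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper computes the Koszul dual of the affine category O at the critical level. Shan, Varagnolo and Vasserot \cite{SVV} proved that the truncated integral blocks of the parabolic category O are Koszul at every non-critical level. Their duality exchanges positive and negative levels, and it exchanges the parabolic and the singular type. Here we treat the remaining level, for all weights and all parabolic types, without truncation.

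The answer has a new shape. A critical block splits into two factors. One is a polynomial ring in infinitely many central variables, and it is dual to an exterior algebra. The other is a noncommutative resolution of a Slodowy slice. For regular integral weights the second factor is dual to the principal block of a small quantum group. Under this duality, integrability for a Levi subalgebra corresponds to translation onto the walls. See Theorem \ref{thm:main}. For the restricted category, in which the center is partly specialized, Koszulity usually fails at singular weights. Theorem \ref{thm:res} gives the exact criterion.

The duality of \cite{SVV} generalizes that of \cite{BGS}, \cite{Ba}. Its versions for Kac-Moody groups \cite{BY}, \cite{AMRW} and for Coxeter groups \cite{RV} concern Hecke categories, which model non-critical blocks. A link between the critical level and small quantum groups was predicted by Lusztig \cite{Lu}. Frenkel and Gaitsgory \cite{FG} described a derived category of critical modules in terms of coherent sheaves. Bezrukavnikov and Lin \cite{BLi} related its t-structure to the noncommutative Springer resolution of \cite{BM}. Both papers work over opers with nilpotent singularities. They do not determine the blocks of O, on which the center acts through a whole formal neighborhood of an oper.

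Our main tool is a description of the deformed critical blocks over this neighborhood, see Theorem \ref{thm:equiv}. We follow the program of Arakawa and Fiebig \cite{AF1}, \cite{AF2}, modeled on \cite{AJS}, \cite{F2}, and we use their multiplicity formulas. The center is no longer the structural algebra of a moment graph. We identify its action by means of the monodromy of opers. In codimension one it has a three dimensional node, where projective modules and tilting bundles can be compared directly. The passage from codimension one to the whole base is close to arguments for highest weight covers \cite{Ro} and for noncommutative crepant resolutions \cite{IW}. The Koszul grading of the resolution comes from \cite{BM}. Its relation to quantum groups comes from \cite{ABG}, \cite{MR}, see also \cite{Ri}, \cite{BBMY}.

Three points are left open. For singular weights we describe the dual through exotic sheaves, not through quantum groups. For a proper parabolic subcategory we obtain the associated graded algebra of a singular quantum block, and we do not prove that the block is isomorphic to it. Finally, we do not discuss the balanced property of \cite{SVV}.

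Section \ref{sec:2} collects the facts we need on Springer resolutions and quantum groups. Section \ref{sec:3} introduces the critical category O and states the main theorem. Section \ref{sec:4} describes the deformed blocks. The main theorem is proved in Section \ref{sec:5}, and Section \ref{sec:6} applies it to the restricted category.

\section{Preliminaries on Koszul rings and Springer resolutions}\label{sec:2}

\subsection{Graded rings}
Our rings and modules carry a $\Z$-grading, called the \emph{degree}. The shift $\langle n\rangle$ raises degrees by $n$. We write $\hom$ for maps of degree zero and $\Hom$ for maps of all degrees. If $A$ is a graded algebra over a base ring placed in degree zero, then $A\gmod$ consists of the graded modules which vanish in large degrees and whose homogeneous components are finitely generated over the base ring.

A Koszul grading $A=\bigoplus_{i\geqslant0}A^i$ is a second grading, compatible with the degree. The Koszul dual is $E(A)=\Ext_A(A^0,A^0)$. Let $V$ be a graded vector space with finite dimensional components, and let $V^*$ be its graded dual. If $A$ is Koszul, then so is $A\otimes S(V)$, with $V$ in Koszul degree one. Its Koszul dual, formed with graded duals, is the super tensor product $E(A)\otimes\Lambda(V^*)$. We call a category Koszul if it is the category of graded modules over such an algebra.

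\subsection{Slodowy slices}
Let $\g$ be a simple complex Lie algebra with Cartan subalgebra $\ft$, Weyl group $W$ and a choice of positive roots. Let $\check\g\supset\ft^*$ be the Langlands dual Lie algebra. Fix $\xi\in\ft^*$ such that $(\xi:\check\alpha)\notin\Z_{<0}$ for each root $\alpha>0$. A root $\alpha$ is \emph{integral} if $(\xi:\check\alpha)\in\Z$.

For $n\in\Z$ let $\h_n\subset\check\g$ be the $n$-eigenspace of $\ad\xi$. The Lie algebra $\h=\bigoplus_n\h_n$ is reductive. Let $\sW$ and $W_\xi$ be the Weyl groups of $\h$ and $\h_0$. Put $I=\sW/W_\xi$, and let $w_0$ be the longest element of $\sW$.

Fix a principal $\mathfrak{sl}_2$-triple $(e,h,f)$ in $\h_0$. The Slodowy slice $\cS=e+\h^f$ contains the Kostant slice $\cS_0=e+\h_0^f$ of $\h_0$. A linear form on $\h_n^f$ has degree $n$. A linear form on the $(-j)$-eigenspace of $\ad h$ in $\h^f$ has \emph{Kazhdan degree} $j+2$. Let $\mathbf z$ be a bihomogeneous basis of the linear forms on $\bigoplus_{n\ne0}\h_n^f$.

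Let $\tilde\h\to\h\times_{\ft^*/\sW}\ft^*$ be the Grothendieck resolution. We identify the abstract Cartan subalgebra with $\ft^*$ through the Borel subalgebra $\mathfrak b^-$ with negative roots, so that $\cO(\gamma)$ is ample for $\gamma$ strictly dominant. The ring $C_0=\C[\cS\times_{\ft^*/\sW}\ft^*]$ is normal and Gorenstein. The preimage $\tilde\cS$ of $\cS$ in $\tilde\h$ is a small resolution of $\Spec C_0$, and it is an isomorphism over the regular elements of $\h$.

\subsection{The noncommutative Springer resolution}
Let $\cE$ be the Bezrukavnikov-Mirkovi\'c tilting bundle on $\tilde\h$. Let $\cE_\cS$ be the sum of one copy of each indecomposable summand of its restriction to $\tilde\cS$, with an equivariant structure for $\xi$. Put
$$N_0=\Gamma(\cE_\cS),\quad \bA=\End(\cE_\cS)^\op=\End_{C_0}(N_0)^\op,\quad A=\bA/\ft\bA,\quad \bar A=A/(\mathbf z).$$
We use the following results of \cite[sec.~1.3--1.5, 2.3, 5.5, 6.3]{BM}.

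\begin{itemize}
\item[(E1)] The bundle $\cE$ is a tilting generator, it has $\cO$ as a summand, and it remains a tilting generator on $\tilde\cS$ and on the Slodowy variety $\tilde\cS\times_{\ft^*}\{0\}$. In particular $\bA$ and $A$ have finite global dimension, and $\bA$, $N_0$ are maximal Cohen-Macaulay over $C_0$.
\item[(E2)] The extended affine braid group acts on $D^b\mathrm{Coh}(\tilde\h)$, linearly over $\C[\h]$. The lattice acts by $\theta_\gamma=\cO(\gamma)\otimes\bullet$. For $w\in\sW$ the functor $T_w$ acts as $w$ over the regular locus. Positive braids are right exact for the t-structure defined by $\cE$. For each simple affine reflection $s$ there is a t-exact $\C[\h]$-linear functor $\cR_s$ which is an extension of $T_s$ by the identity.
\item[(E3)] The algebra $A$ has a Koszul grading compatible with the degree and with the Kazhdan grading of $\C[\cS]$.
\end{itemize}
The algebra $E(A)$ is finite dimensional. It is the Ext-algebra, on the Slodowy variety, of the irreducible exotic sheaves supported on the Springer fiber of $e$.

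\begin{lemma}\label{lem:Abar}
The algebra $\bar A$ is finite dimensional and self-injective. It has $\sharp I$ simple modules.
\end{lemma}

\begin{proof}
A basis of $\ft$ together with $\mathbf z$ is a homogeneous system of parameters of $C_0$. Hence it is a regular sequence on $\bA$. The trace pairing gives $\bA\simeq\Hom_{C_0}(\bA,C_0)$, since both sides are reflexive. Reducing modulo the sequence gives the first claim. By (E1) the number of simple modules is the rank of the Grothendieck group of the Springer fiber. This rank is its Euler characteristic \cite[sec.~7]{BMR}, that is, the number $\sharp I$ of its $\xi$-fixed points.
\end{proof}

\begin{lemma}\label{lem:flop}
For $w\in\sW$, the complex $T_w^{-1}\cE$ is a vector bundle, and $\Ext^{>0}(T_w^{-1}\cE,\cE)=0$. In particular, every $\sW$-translate of $\cE$ over the regular locus extends to a vector bundle on $\tilde\h$.
\end{lemma}

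\begin{proof}
The vanishing holds because $T_w$ is right exact. A skyscraper sheaf $\cO_y$ lies in the heart, so $T_w\cO_y\in D^{\leqslant0}$. If $\gamma$ is strictly dominant, then $\theta_\gamma T_w^{-1}$ is a positive braid. Thus $T_w\cO_y\simeq T_w\theta_\gamma^{-1}\cO_y\in D^{\geqslant0}$. So $\Ext^i(T_w^{-1}\cE,\cO_y)=0$ for $i\neq0$ and all $y$.
\end{proof}

\subsection{Small quantum groups}\label{sec:uq}
Assume here that $\xi$ is regular and integral, so that $\h=\check\g$ and $e=0$. Let $\widehat W$ be the affine Weyl group of $\g$. Let $\ell$ be an odd integer which exceeds the Coxeter number and is prime to the index of connection, and to $3$ in type $G_2$. Let $\mathfrak u$ be the small quantum group of $\check\g$ at a primitive $\ell$-th root of unity.

For a weight $\mu$ in the closed fundamental alcove, let $\bU_\mu$ be the block of finite dimensional weight graded $\mathfrak u$-modules attached to $\widehat W\bullet\mu$. Let $U_\mu$ be the basic algebra of the corresponding block of $\mathfrak u$. The adjoint torus $\check T$ of $\check\g$ acts on $U_\mu$, and $\bU_\mu$ is the category of equivariant modules. The cocharacter $\xi$ defines a degree on $U_\mu$, as it does on $A$. The algebra $U_0$ is Koszul \cite{AJS}.

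Let $\nu$ be the set of simple affine reflections which fix $\mu$, and let $W_\nu$ be the group they generate. We call $\nu$ the \emph{singular type} of $\mu$. Every set of finite simple reflections occurs. The translation functor $T:\bU_0\to\bU_\mu$ has an exact biadjoint $T'$, and $[TT'M]=\sharp W_\nu\,[M]$. It induces a bijection from the simple modules that it does not kill onto the simple modules of $\bU_\mu$. It kills a simple module if and only if the translation onto the $s$-wall does so for some $s\in\nu$. See \cite[sec.~7]{AJS}.

We will use the following known result.
\begin{itemize}
\item[(Q)] There is a $\check T$-equivariant isomorphism of Koszul algebras $E(A)\simeq U_0$. A simple $A$-module is killed by $\cR_s$ if and only if the corresponding simple $\mathfrak u$-module is not killed by the translation onto the $s$-wall.
\end{itemize}
Indeed, \cite{ABG} identifies the simple modules in the principal block of Lusztig's quantum group with the intersection complexes on the affine Grassmannian. It computes their extensions on the Springer resolution, compatibly with Frobenius twists. By \cite{MR} these complexes correspond to the Bott-Samelson summands from which $\cE$ is built, up to dualizing. The two conditions in (Q) both say that the intersection complex is not equivariant for the minimal parahoric subgroup of type $s$. Restriction to $\mathfrak u$, as in \cite{BLa}, gives $A\simeq E(U_0)$. See also \cite[sec.~8]{BBMY}, and \cite{Ri} for the modular analogue.

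\section{Affine Lie algebras and the critical category $\bO$}\label{sec:3}

\subsection{The parabolic category $\bO$}
Let $\bg$ be the affine Lie algebra of $\g$, with its derivation $\partial$. All $\bg$-modules have the critical level, and their degree is the eigenvalue of $\partial$. For $x=(w,n)\in I\times\Z$, let $\Delta(x)$, $\nabla(x)$, $L(x)$ be the Verma, dual Verma and simple modules whose highest weight vector has the $\ft$-weight $w\xi-\rho$ and the degree $n$.

Let $\bO_\xi$ be the category of weight modules with finite dimensional weight spaces, vanishing in large degrees, whose simple subquotients are among the $L(x)$. By the Kac-Kazhdan theorem, the critical blocks of the category O are the categories $\bO_\xi$, up to adding a constant to $\partial$.

A \emph{parabolic type} is a proper subset $\nu$ of the set of simple affine reflections. It defines a finite dimensional Levi subalgebra $\fm_\nu\subset\bg$. Let $\bO^\nu_\xi\subset\bO_\xi$ be the Serre subcategory of the $\fm_\nu$-locally finite modules.

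\subsection{The main result}
Let $V$ be a graded vector space with
$$\dim V_n=\operatorname{rk}\g-\dim\h_n^f,\qquad n\in\Z.$$
These numbers are non-negative by Lemma \ref{lem:oper} below, and $V_0=0$.

\begin{thm}\label{thm:main}
Let $\xi$ and $\nu$ be arbitrary.

(a) There is an equivalence $\bO_\xi\simeq(A\otimes S(V))\gmod$ which commutes with shifts. Let $1_\nu\in A$ be the sum of the primitive idempotents attached to the simple modules of $\bO^\nu_\xi$, and put $A^\nu=A/A(1-1_\nu)A$. Then $\bO_\xi^\nu\simeq(A^\nu\otimes S(V))\gmod$.

(b) The category $\bO^\nu_\xi$ is Koszul, and its Koszul dual is $E(A^\nu)\otimes\Lambda(V^*)$. The algebra $E(A^\nu)$ is finite dimensional. It is the subalgebra of $1_\nu E(A)1_\nu$ generated in Koszul degrees $0$ and $1$.

(c) Assume that $\xi$ is regular and integral. The Koszul dual of $\bO_\xi$ is $U_0\otimes\Lambda(V^*)$. If $\mu$ has the singular type $\nu$, then the Koszul dual of $\bO^\nu_\xi$ is $(\gr U_\mu)\otimes\Lambda(V^*)$, where $\gr$ refers to the radical filtration.
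\end{thm}

\section{Opers, deformed category $\bO$ and localization}\label{sec:4}

\subsection{Opers}
Let $p$ be the sum of the simple root vectors of a Borel subalgebra $\check{\mathfrak b}\supset\ft^*$ of $\check\g$. Let $\check{\mathfrak n}$ be the nilradical of the opposite Borel subalgebra, and let $p+\mathfrak c$ be the Kostant slice. An oper on the punctured disc has a unique representative
$$t\partial_t+p+\sum_nv_nt^{-n},\qquad v_n\in\mathfrak c.$$
By the Feigin-Frenkel theorem, the coordinates of the $v_n$ are topological generators of the center at the critical level. Those of $v_n$ have degree $n$.

Let $K$ be a graded module over the commutative algebra $S(\ft[t,t^{-1}])$, vanishing in large degrees. Write $\chi_n$ for the $\ft^*$-valued operator given by $\ft t^n$. The center acts on the Wakimoto module $M(K)$ through the oper defined by the connection
\begin{equation}\label{eq:miura}
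t\partial_t+p+\rho+\sum_n\chi_nt^{-n}.
\end{equation}
See \cite[chap.~6, 8]{Fr}. We have used a Chevalley involution to normalize the sign.

Let $D_0$ be the oper such that $v_n=0$ for $n\ne0$ and $p+v_0$ is conjugate to $\xi+e$. The center acts on each $L(x)$ through $D_0$. Let $\hat Z$ be the ring of finite sums of homogeneous formal series in the coordinates centered at $D_0$. We use the notation $[[\ ]]$ and the word \emph{completion} in this graded sense. The next lemma is an equivariant formal version of an observation of \cite{FZ}.

\begin{lemma}\label{lem:oper}
The ring $\hat Z$ is isomorphic to the completion of $\C[\cS]\otimes S(V)$ at $(e,0)$, in such a way that the following holds. If a deformation of $D_0$ over a finite dimensional local algebra $K$ maps to the point $e+\sum_ns_n\in\cS(K)$, with $s_n\in\h_n^f\otimes K$, then it is gauge equivalent over $K[t,t^{-1}]$ to
$$t\partial_t+\xi+e+\sum_ns_nt^{-n}.$$
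\end{lemma}

\begin{proof}
After a constant gauge transformation we have $D_0=t\partial_t+\xi+e$. It acts on $\check\g\,t^{-n}$ by $\ad\xi-n+\ad e$. Thus $\mathfrak s=\bigoplus_n\h_n^ft^{-n}$ is a complement to its image in $\check\g[t,t^{-1}]$. Choose a graded complement $\mathfrak k$ to its kernel. By induction on the order of nilpotency of the maximal ideal $\fm_K$, each deformation of $D_0$ is uniquely of the form $\exp(c)\cdot(D_0+s)$ with $c\in\mathfrak k\otimes\fm_K$ and $s\in\mathfrak s\otimes\fm_K$. By uniqueness, this defines a graded homomorphism $\C[\cS]\to\hat Z$.

In degree $n$, the tangent map is the projection of $\mathfrak c$ to the cokernel of $\ad(p+v_0)-n$. It is onto, because $\check\g=\mathfrak c+[p,\check\g]$ and the other terms have a higher order for the principal grading. Hence the coordinates of $\cS$ are part of a homogeneous system of coordinates of $\hat Z$. The remaining ones span a space with the graded dimension of $V$.
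\end{proof}

Let $Z$ be the union of $\mathbf z$ and of a homogeneous basis of $V$. Let $Z_+$, $Z_-$ be the subsets of the elements of positive and negative degree.

A Verma module is killed by $Z_+$ and is free over $\C[Z_-]$. The quotient $\bar\Delta(x)=\Delta(x)/(Z_-)$ is the \emph{restricted Verma module}. Its character is that of a Wakimoto module $M(K)$ with $\dim K=1$. Dually, $\nabla(x)$ is cofree over $\C[Z_+]$, because the Chevalley anti-involution preserves the center and reverses degrees. See \cite{AF1}, \cite{AF2}. We also need \cite[thm.~1.2]{AF1}, which says the following.
\begin{itemize}
\item[(M1)] We have $[\bar\Delta(w,n):L(w_0,m)]=\delta_{n,m}$. In particular, if $\sharp I=1$ then $\bar\Delta(x)$ is simple.
\item[(M2)] Assume that $\pm\alpha$ are the only integral roots, with $\alpha>0$ and $k=(\xi:\check\alpha)>0$. Then $[\bar\Delta(y):L(1,0)]$ is $1$ for $y=(1,0)$ and $y=(s_\alpha,k)$, and it is $0$ otherwise.
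\end{itemize}
These formulas hold over the fields which occur below, since these fields embed into $\C$.

\subsection{Deformed category $\bO$}
Let $R$ be the completion of $S(\ft)$ at $0$, let $Q$ be its fraction field and let $\tau\in\ft^*\otimes R$ be the tautological weight. For an integral root $\alpha$, let $R_\alpha$ be the completed local ring of $R$ at $(\check\alpha)$. Below, $R'$ stands for $R$, $R_\alpha$ or $Q$.

We define $\bO_{R'}$ like $\bO_\xi$, using $(\bg,R')$-bimodules whose $\ft$-weights are shifted by $\tau$ and whose weight spaces are finitely generated over $R'$. The level and the degree are not deformed. The category $\bO_\xi$ consists of the objects of $\bO_R$ killed by the maximal ideal of $R$. We keep the notation $\Delta(x)$, $\nabla(x)$, $L(x)$ in $\bO_{R'}$. Let $\bO_{R'}^\Delta$ be the subcategory of modules with a finite Verma flag. The ring $\hat Z$ acts on $\bO_R$, because monomials of large degree in $Z_+$ kill any given vector. It acts on $\bO_{R'}$ by base change.

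In the subcategory of modules which vanish in degrees $>m$, the module $L(x)$ has a projective cover $P^m(x)$. It has a finite Verma flag, and $\hom(P^m(x),\bullet)$ commutes with base change \cite[thm.~2.7]{F1}. These modules form a projective system $P(x)$. The exact functors $\hom(P(x),\bullet)$ identify each truncation of $\bO_{R'}$ with a category of modules over the endomorphisms of the $P^m(x)$, see \cite{F2}. For a functor $\Psi$ with graded values we write $\Psi P(x)=\varprojlim_m\Psi P^m(x)$, the limit being taken in each degree.

\begin{lemma}\label{lem:free}
Let $\Psi$ be an exact $R'$-linear functor from $\bO^\Delta_{R'}$ to graded $R'$-modules which commutes with shifts. Assume that each $\Psi\Delta(y)$ is free of finite rank over $R'[Z_-]$. Then $\Psi P(x)$ is topologically free over $R'[[Z]]$. Its reduction modulo $Z$ is filtered by the modules $\Psi\Delta(y)/(Z_-)$, and $y$ occurs $[\bar\Delta(y):L(x)]$ times. Here multiplicities are taken over the residue field of $R'$.
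\end{lemma}

\begin{proof}
Order $I\times\Z$ first by the degree, and then by a total order on $I$ refining the order of the weights $w\xi$. Each $M\in\bO^\Delta_{R'}$ has a functorial filtration with subquotients
$$\Delta(y)\otimes_{R'}\hom(M,\nabla(y))^*.$$
Hence $\Psi P(x)$ has a complete filtration with associated graded
$$\bigoplus_{w\in I}\Psi\Delta(w,0)\otimes_{R'}G_w,\qquad G_w=\bigoplus_n\hom(P(x),\nabla(w,n))^*.$$
The variables $Z_-$ preserve the filtration and act on the first factor. The variables $Z_+$ shift the filtration and act on the second one.

The components of $G_w$ are free of finite rank over $R'$. Over the residue field, $\nabla(w,n)$ is cofree over $Z_+$, and $\hom(P(x),\bullet)$ is exact. By Nakayama's lemma $G_w$ is therefore free over $R'[Z_+]$, with $[\bar\Delta(w,n):L(x)]$ generators in degree $n$. The lemma follows by lifting a basis.
\end{proof}

At this point we do not know that $\Psi P(x)$ has finite rank. Its basis is only bounded below and finite in each degree.

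\subsection{The functor $\V$}
For $M\in\bO_R$ put
$$\V M=\bigoplus_n\hom(P(w_0,n),M).$$
We define $\V$ on $\bO_{R'}$ with the base change of $P(w_0,n)$. It is exact and commutes with base change. By (M1), the module $\V\Delta(w,n)$ is free over $R'[Z_-]$ with one generator, of degree $n$. So Lemma \ref{lem:free} applies to $\V$.

Over $Q$ the restricted Verma modules are simple, by (M1). Thus $\V L(w,n)=Q\langle n\rangle$, and the base change of $P(w_0,n)$ is $\bigoplus_wP(w,n)$. By Lemma \ref{lem:free}, the module $\V P(w,0)$ is free of rank one over $Q[[Z]]$. So $\V$ gives an equivalence
\begin{equation}\label{eq:generic}
\bO_Q\simeq\prod_{w\in I}Q[Z]\gmod.
\end{equation}

Now put
$$C=C_0\otimes_{S(\ft)}R\otimes S(V),\qquad \bar C=C/(Z)=\C[\cS_0]\otimes_{S(\ft)^\sW}R.$$
For $w\in I$, let $R_w$ be the quotient of $\bar C$, isomorphic to $R$, given by the point $w^{-1}\tau$ of $\ft^*/W_\xi\simeq\cS_0$. Since $C/(Z_+)=\bar C[Z_-]$, we get a quotient $C(w)=R_w[Z_-]$ of $C$.

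\begin{prop}\label{prop:center}
The actions of $\hat Z$ and $R$ make $\V$ a functor to $C\gmod$. We have $\V\Delta(w,n)=C(w)\langle n\rangle$.
\end{prop}

\begin{proof}
Let $F\in S(\ft)^\sW$. View it as an invariant function on $\h$, and let $F_\cS\in\hat Z$ be its restriction to $\cS$. We must show that $c=F_\cS-F(\tau)$ acts by zero on $\bO_R$.

First, consider a finite dimensional graded local quotient $K$ of $R[\chi_n\,;\,n\neq0]$, with $\chi_0=w\xi-\rho+\tau$. The connection \eqref{eq:miura} has Laurent polynomial coefficients. So it has a monodromy around the unit circle, which is a $K$-point of the simply connected group of $\check\g$. Put $\sigma=\exp(-2\pi i\xi)$. Since the connection takes values in $\check{\mathfrak b}$, the monodromy lies in a Borel subgroup, and its component in the torus is $\sigma\exp(-2\pi i\tau)$.

Let $s\in\cS(K)$ be the point given by Lemma \ref{lem:oper}. The normal form in that lemma has the fundamental solution $t^{-\xi}t^{-s}$. So the monodromy is also conjugate to $\sigma\exp(-2\pi is)$. The centralizer of $\sigma$ is connected with Lie algebra $\h$. Therefore the class functions on the formal neighborhood of $\sigma$ are the invariant functions on the formal neighborhood of $0$ in $\h$. We deduce that $F(s)=F(\tau)$. Thus $c$ kills $M(K)$. Passing to the limit, it kills $M(K)$ whenever $K$ is the quotient of $R[\chi_n\,;\,n\ne0]$ by a monomial ideal of finite colength.

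On the factor $w$ of \eqref{eq:generic}, the element $c$ acts as a series $c_w\in Q[[Z]]$. By the above, $c_w$ is killed by the Miura homomorphism $Q[[Z]]\to Q[[\chi_n\,;\,n\neq0]]$. We claim that this homomorphism is invertible. A tangent vector $\chi t^n$ in the kernel of the tangent map satisfies
$$\chi=\bigl(n+\ad(p+w\xi+\tau)\bigr)(y)\quad\text{for some }y\in\check{\mathfrak n}\otimes Q.$$
This operator preserves $\check{\mathfrak b}$. Its eigenvalues on $\check\g/\check{\mathfrak b}$ are of the form $n+(w\xi+\tau:\check\alpha)$, so they are non-zero in $Q$. Hence $y=0$ and $\chi=0$. The tangent spaces have the same dimension in each degree, so the claim follows. Thus $c$ vanishes on $\bO_Q$. Since the modules $P^m(x)$ are torsion free, it vanishes on $\bO_R$.

Finally, the degree zero part of the center acts on $\Delta(w,n)$ through the invariants of $w\xi+\tau$. The corresponding point $s\in\cS_0$ is such that $\xi+s$ has the same invariants as $\xi+w^{-1}\tau$. The map $\ft^*/W_\xi\to\ft^*/W$ is \'etale at $\xi$. So $s$ is the point defining $R_w$.
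\end{proof}

\begin{prop}\label{prop:ff}
The functor $\V$ is fully faithful on $\bO_{R'}^\Delta$.
\end{prop}

\begin{proof}
For $R'=Q$ this follows from \eqref{eq:generic}, because the quotients $R_w$ of $\bar C$ are distinct. It remains to show the following. If $\varpi$ is a prime element of $R'$ and $g:M\to M'$ is a morphism such that $\V g$ is divisible by $\varpi$, then $g$ is divisible by $\varpi$.

The image of $M$ in $M'/\varpi M'$ is killed by $\V$. If it is not zero, it has a subquotient which is a non-zero submodule of some $\Delta(x)/\varpi\Delta(x)$. This submodule contains a singular vector. Since enveloping algebras over $R'/(\varpi)$ are domains, that vector generates a copy of some $\Delta(y)/\varpi\Delta(y)$. The latter is not killed by $\V$, a contradiction.
\end{proof}

\subsection{Localization in codimension one}
Put
$$N=N_0\otimes_{C_0}C,\qquad \bB=\End_C(N)^\op=\bA\otimes_{S(\ft)}R\otimes S(V).$$

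\begin{lemma}\label{lem:ext}
(a) The module $\Hom_C(N,C(w))$ is free of finite rank over $R[Z_-]$.

(b) An element of $\Ext^1_C(N,C(w))$ which vanishes after base change to each $R_\alpha$ is zero.
\end{lemma}

\begin{proof}
The variables in $V$ only contribute a free base change, so we omit them. Then $X=\Spec C(w)$ is an affine space of finite dimension over $\Spec R$. It parametrizes the pairs $(s_0+s_-,\tau)$, where $s_0\in\cS_0$ has the invariants of $w^{-1}\tau$ and $s_-\in\mathfrak v^f$ with $\mathfrak v=\bigoplus_{n<0}\h_n$.

Let $X'\subset X$ be the locus where $s_0+s_-$ is not regular in $\h$. It lies over the root hyperplanes. The affine space $e+\mathfrak v$ contains regular elements. A generic point of it is conjugate to a point of $e+\mathfrak v^f$, because $\mathfrak v=[\mathfrak v,e]+\mathfrak v^f$. So $X'$ does not contain the closed fiber of $X\to\Spec R$. This map is open, hence $X'$ contains no fiber. Consequently $X'$ has codimension at least two, and each of its points of codimension two lies over some prime $(\check\alpha)$.

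For $w=1$, the pair $(s_0,\tau)$ determines a Borel subalgebra of $\h_0$. Adding $\mathfrak v$ to it gives a lift $X\to\tilde\h$. For a general $w$, the map $X\to\h\times_{\ft^*/\sW}\ft^*$ is a $\sW$-translate of this one. By Lemma \ref{lem:flop}, the pull-back of $N$ to $X\setminus X'$ extends to a vector bundle on $X$. The module $\Hom_C(N,C(w))$ is reflexive, so it is the dual of this bundle. It is graded and projective, hence free. This proves (a).

Apply $\Hom_C(\bullet,C(w))$ to a resolution of $N$ by finite free modules. We get a complex $K^0\to K^1\to\cdots$ of finite free $C(w)$-modules. By (a), the cokernel of $K^0\to K^1$ has projective dimension at most two. So its associated primes have height at most two. The module $\Ext_C^1(N,C(w))$ is contained in this cokernel and is supported on $X'$. Thus its associated primes lie over the primes $(\check\alpha)$, which proves (b).
\end{proof}

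Fix a positive integral root $\alpha$, and let $\kk$ be the residue field of $R_\alpha$. The maximal ideals of $\bar C\otimes_RR_\alpha$ correspond to the orbits $o$ of $s_\alpha$ in $I$. Let $C_o$, $N_o$ be the completions of $C\otimes_RR_\alpha$, $N\otimes_RR_\alpha$ at the corresponding ideal. The ring $C_o$ is free of rank $\sharp o$ over $R_\alpha[[Z]]$. An object of $(C\otimes_RR_\alpha)\gmod$ is a direct sum of modules over the rings $C_o$.

\begin{lemma}\label{lem:node}
(a) If $\sharp o=1$, then $N_o$ is free over $C_o$.

(b) Let $o=\{w,s_\alpha w\}$ with $k=(w\xi:\check\alpha)>0$. Put $J=\V P(w,0)$, computed in $\bO_{R_\alpha}$. Then $N_o$ is a direct sum of shifts of $C_o$ and $J$.
\end{lemma}

\begin{proof}
The point of $\cS_0$ attached to $o$ is regular in $\h_0$. Only the roots $\pm w^{-1}\check\alpha$ vanish on its semisimple part. In case (a) these are roots of $\h_0$. So the point is regular in $\h$, and $N$ is locally free there.

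In case (b) the point is semisimple, and its centralizer has semisimple rank one. Since $\cS$ is transversal to the orbits, the resolution $\tilde\cS\to\Spec C_0$ is smoothly equivalent, near this point, to the one for $\mathfrak{sl}_2$. The non-regular locus of $\cS$ is smooth there, of codimension three, and its normal space has the degrees $0,\pm k$. So we can remove two variables $u,v$ from $Z$ in such a way that the set $Z'$ of the other ones cuts out a transversal slice. We get a node
$$C_1=C_o/(Z')\simeq\kk[[u,v,y,z]]/(uv-yz).$$
The base change of $\tilde\cS$ to $C_1$ is one of its two small resolutions. Put $J_\pm=\Gamma(\cO(\pm1))$, the degree being taken on the exceptional line. By Kn\"orrer's theorem \cite{Kn}, every graded maximal Cohen-Macaulay $C_1$-module is a sum of shifts of $C_1$, $J_+$, $J_-$. Moreover $C_1\oplus J_+$ has no first self-extensions.

We claim that $J_-$ does not occur in $N_o/(Z')$. Otherwise $\cO(-1)$ is a summand of $\cE$ on the small resolution. The reflection $s_\alpha$ exchanges $J_+$ and $J_-$, so $\cO(1)$ is then a summand of the vector bundle $T_{s_\alpha}^{-1}\cE$. Since $H^1(\cO(-2))\neq0$, this contradicts Lemma \ref{lem:flop} and base change.

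Next, by Lemma \ref{lem:free} and (M2), the module $J$ is free of rank two over $R_\alpha[[Z]]$, and
$$J/(Z)\simeq(R_w\oplus R_{s_\alpha w}\langle k\rangle)\otimes_RR_\alpha.$$
So $J/(Z')$ is a maximal Cohen-Macaulay $C_1$-module of rank one. To identify it, reduce $C_1$, $J_+$, $J_-$ modulo $(u,v)$ and invert $\check\alpha$. We obtain the sum of the fibers of $\cO$, $\cO(1)$, $\cO(-1)$ at the two fixed points of the exceptional line. The fixed point attached to $R_w$ is $w^{-1}\mathfrak b^-$. The tangent line at this point has the root $w^{-1}\check\alpha$, so a coordinate on it has degree $k$. Hence the degree of the fiber at $s_\alpha w$ exceeds the degree of the fiber at $w$ by $0$, $k$, $-k$ in the three cases. Therefore $J/(Z')$ is a shift of $J_+$.

It follows that $N_o$ has the same reduction modulo $Z'$ as a sum of shifts of $C_o$ and $J$. Both modules are flat over the variables $Z'$, and their common reduction has no first self-extensions. So an isomorphism of the reductions lifts step by step, along the monomial ideals of finite colength in $Z'$. By completeness it lifts to $C_o$.
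\end{proof}

\begin{prop}\label{prop:Phi}
The functor $\Phi=\Hom_C(N,\V(\bullet)):\bO_R^\Delta\to\bB\gmod$ is exact and fully faithful.
\end{prop}

\begin{proof}
Since $C$ is a summand of $N$, the second claim follows from Proposition \ref{prop:ff}. Over $R_\alpha$, with $J$ as in Lemma \ref{lem:node}, the same proposition gives $\hom_C(J,\V M)=\hom(P(w,0),M)$. Here we use that $J$ is finitely generated, so that a map from $J$ to $\V M$ factors through some $\V P^m(w,0)$. Thus $\Phi$ is exact over $R_\alpha$, by Lemma \ref{lem:node}.

Now let $0\to\Delta(w,n)\to M\to M''\to0$ be exact in $\bO_R^\Delta$. The connecting map $\Phi M''\to\Ext^1_C(N,C(w)\langle n\rangle)$ vanishes over each $R_\alpha$. By Lemma \ref{lem:ext}(b) it is zero. Every surjection whose kernel has a Verma flag is a composition of such surjections $M\to M''$. So $\Phi$ is exact.
\end{proof}

\subsection{The equivalence}

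\begin{thm}\label{thm:equiv}
The functor $\Phi$ extends to an equivalence $\bO_R\simeq\bB\gmod$. It commutes with shifts and is linear over $R$ and $\hat Z$.
\end{thm}

\begin{proof}
Put $H=\Phi P(x)$. By Lemmas \ref{lem:free}, \ref{lem:ext}(a) and Proposition \ref{prop:Phi}, it is topologically free over $R[[Z]]$. Let $H'$ be its quotient by the closure of $VH$. A basis of $\ft$ together with $\mathbf z$ is a regular sequence on both $\bA$ and $H'$. Let $\bar H$ be the quotient of $H'$ by this sequence. For each simple right $\bar A$-module $L$ we have
$$\Tor^{\bar A}_i(L,\bar H)=\Tor^{\bA}_i(L,H').$$
By (E1), this vanishes for large $i$. Since $\bar A$ is finite dimensional and self-injective, the module $\bar H$ is projective. It is bounded below and finite dimensional in each degree. So it is a direct sum of modules $\bar A1_i\langle n\rangle$, with $1_i$ a primitive idempotent and with finitely many summands for each $n$.

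Let $\hat\bB$ be the completion of $\bB$. Lifting the generators, we get a map to $H$ from the product of the corresponding modules $\hat\bB1_i\langle n\rangle$. Both sides are topologically free over $R[[Z]]$, and the map is invertible modulo the maximal ideal. Hence it is invertible.

The kernel of $H\to\Phi P^m(x)$ is filtered by the modules $\Phi\Delta(w,n)$ with $n>m$, and its quotient vanishes in large degrees. Thus these kernels define the same topology as the closed submodules generated by the elements of large degree. In particular, the projection to a factor of the product is an endomorphism of the projective system $\Phi P^m(x)$. By Proposition \ref{prop:Phi}, the ring of such endomorphisms is $\varprojlim_m\hom(P^m(x),P^m(x))$, which is local. So there is only one factor, and $\Phi P(x)\simeq\hat\bB1_i\langle n\rangle$.

By full faithfulness, the modules $\Phi P(w,0)$ with $w\in I$ are pairwise non-isomorphic, even up to shift. By Lemma \ref{lem:Abar} they exhaust the modules $\hat\bB1_i$ up to shift. So $\Phi$ identifies the $P(x)$ and their morphisms with the $\hat\bB1_i\langle n\rangle$ and their continuous morphisms. The category $\bO_R$ is recovered from the former as the union of its truncations, and $\bB\gmod$ is recovered in the same way from the latter. The resulting equivalence agrees with $\Phi$ on $\bO_R^\Delta$. It is linear because $\Phi$ is.
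\end{proof}

\section{Proof of the main theorem}\label{sec:5}

\subsection{The general case}
Part (a) of Theorem \ref{thm:main} follows from Theorem \ref{thm:equiv}, by restriction to the modules killed by the maximal ideal of $R$. For part (b) we need the Leray-Hirsch argument below. It replaces the geometric one of \cite[thm.~3.5.3]{BGS}, used in \cite{SVV}.

\begin{lemma}\label{lem:LH}
Let $L$, $L'$ range over the simple $A^\nu$-modules, up to shift. The maps $\Ext_{A^\nu}(L,L')\to\Ext_A(L,L')$ are injective, and
$$\dim1_\nu E(A)1_\nu\leqslant\sharp W_\nu\sum_{L,L'}\dim\Ext_{A^\nu}(L,L').$$
\end{lemma}

\begin{proof}
Write $\fm=\fm_\nu$. Choose an element $d$ of the affine Cartan subalgebra on which the simple roots of $\fm$ vanish and the other simple roots take the value $1$. Truncate $\bO_\xi$ and $\bO_\xi^\nu$ by an upper bound on the real parts of the eigenvalues of $d$. Call the resulting categories $\bO'$ and $\bO'^\nu$. They have enough projectives. An indecomposable projective of $\bO'$ is a summand of a module induced from the parabolic subalgebra. Each $d$-eigenspace of this induced module is a sum of tensor products of a finite dimensional $\fm$-module and a projective one. So restriction to the category O of $\fm$ preserves projectives.

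Let $\pi:\bO'\to\bO'^\nu$ be the functor of the largest $\fm$-finite quotient. It is left adjoint to the inclusion and can be computed over $\fm$. Thus its derived functor $L\pi$ commutes with restriction to $\fm$.

Lift a projective resolution of $M\in\bO'$ to the first order deformation over $R$. The square of the lifted differential gives a linear map $\ft^*\to\Ext^2(M,M)$, compatible with restriction to $\fm$. For a finite dimensional simple $\fm$-module, these classes generate its Ext-algebra in the category O of $\fm$. This algebra is the cohomology of the flag variety of $\fm$, and there are no extensions between distinct finite dimensional simple modules. Note that $\ft^*$ surjects onto the weights of $[\fm,\fm]$, because $\nu$ is proper.

Choose monomials $c_1=1,c_2,\dots,c_r$, with $r=\sharp W_\nu$, which form a basis of this cohomology. For $M\in\bO'^\nu$ they define, by adjunction, a morphism
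$$L\pi(M)\to\bigoplus_jM[\deg c_j].$$
It is invertible, since it is so over $\fm$. Hence, for $M'\in\bO'^\nu$, we have
\begin{equation}\label{eq:LH}
\Ext_{\bO'}(M,M')=\bigoplus_j\Ext_{\bO'^\nu}(M,M')\,c_j.
\end{equation}

The algebras $A$ and $A^\nu$ are finite over $\C[\cS]$. By the Artin-Rees lemma, every extension class between their graded simple modules is represented by finite dimensional graded modules, and so is every relation between such classes. Letting $V$ act by zero, we view these modules in a sufficiently large truncation. In the other direction we can forget the action of $V$. A class over $A^\nu$ which vanishes over $A$ vanishes in $\bO'$ for a large truncation. By \eqref{eq:LH} it vanishes in $\bO'^\nu$, hence over $A^\nu$. Similarly, \eqref{eq:LH} shows that $1_\nu E(A)1_\nu$ is spanned by the products of the $c_j$ with classes coming from $A^\nu$. This gives the inequality.
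\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(b)]
The grading (E3) induces a positive grading on $A^\nu$, and the injections in Lemma \ref{lem:LH} are homogeneous. So $A^\nu$ is Koszul, and $E(A^\nu)$ is a subalgebra of $1_\nu E(A)1_\nu$. It is finite dimensional and is generated in Koszul degrees $0$ and $1$. In these degrees it is equal to $1_\nu E(A)1_\nu$, because the $A^\nu$-modules form a Serre subcategory. Tensoring with $S(V)$ finishes the proof.
\end{proof}

\subsection{The regular case}
Assume that $\xi$ is regular and integral. The first claim of Theorem \ref{thm:main}(c) follows from (b) and (Q). For the second one we must identify the idempotent $1_\nu$.

\begin{lemma}\label{lem:descent}
The module $L(x)$ is $\fm_{\{s\}}$-finite if and only if it is killed by $\cR_s$.
\end{lemma}

\begin{proof}
We use Theorem \ref{thm:equiv} to view modules killed by $Z$ as modules over $\bA$. The deformed module $\bar\Delta(w,n)$ is free over the completion of $\C[\cS_0]=\C[\ft^*]$. So is its image by the exact linear functor $\cR_s$. Therefore the class of $\cR_s\bar\Delta(w,n)$ can be computed at the generic point of $\cS_0$.

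There $\bar\Delta(w,n)$ is the skyscraper sheaf at $w^{-1}\mathfrak b^-$, placed in degree $n$. For $s\in W$ the functor $T_s$ takes it to $\bar\Delta(sw,n)$. The fiber of $\cO(\gamma)$ at this point has degree $-(w\xi:\gamma)$. So $\theta_\gamma$ takes it to $\bar\Delta(w,n-(w\xi:\gamma))$. These are the formulas for the $\bullet$-action of $\widehat W$ at the critical level. By (E2), for each simple affine reflection $s$ we get
$$[\cR_s\bar\Delta(y)]=[\bar\Delta(y)]+[\bar\Delta(s\bullet y)].$$

Expand $[L(x)]=\sum_ya_y[\bar\Delta(y)]$, a sum which is bounded above in degree. Since $\cR_s$ is exact and moves degrees by a bounded amount, it kills $L(x)$ if and only if $a_{s\bullet y}=-a_y$ for all $y$. The denominator of the character of $\bar\Delta(y)$ is the product over the positive real roots, so it is anti-invariant in the usual sense. Thus the condition holds if and only if $L(x)$ is integrable for $\fm_{\{s\}}$.
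\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:main}(c)]
By (Q) and Lemma \ref{lem:descent}, the idempotent $1_\nu\in U_0$ corresponds to the simple modules which are not killed by the translation functor $T:\bU_0\to\bU_\mu$. Put $U'=1_\nu U_01_\nu$. The faithful functor $T'$ takes the projective cover of $TL$ to the projective cover of $L$. So it gives an equivariant embedding $U_\mu\subset U'$, and the restriction of $1_\nu M$ to $U_\mu$ is $TM$. By adjunction we have
$$\dim U'=\sharp W_\nu\dim U_\mu.$$

Filter $U_\mu$ by its intersections with the ideals $U_0^{\geqslant i}$. The associated graded algebra $G$ is a subalgebra of $U'$ which contains $U'^{\,0}$. We claim that it contains $U'^{\,1}$. If not, there is a non-split extension $0\to L\to M\to L'\to0$ in $\bU_0$, with $L$, $L'$ simple and not killed by $T$, whose image by $T$ splits. By adjunction, a splitting gives a map $T'TL'\to M$ whose composition with $M\to L'$ is not zero. This map is onto because $M$ does not split. So $TL$ is a composition factor of $TT'TL'$, which forces $L\simeq L'$. This is impossible, since the simple modules in $\bU_0$ have no self-extensions. The claim is proved.

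By part (b), we deduce that $E(A^\nu)\subset G$. On the other hand, Lemma \ref{lem:LH} gives
$$\dim E(A^\nu)\geqslant\dim U'/\sharp W_\nu=\dim G.$$
Hence $G=E(A^\nu)$. In particular $G$ is generated in Koszul degrees $0$ and $1$. So our filtration of $U_\mu$ is the radical filtration, and $\gr U_\mu\simeq E(A^\nu)$.
\end{proof}

\section{Application to the restricted category $\bO$}\label{sec:6}

Let $\bar\bO_\xi\subset\bO_\xi$ be the restricted category of \cite{AF2}. It consists of the modules killed by all central elements of non-zero degree. By Theorem \ref{thm:equiv} we have $\bar\bO_\xi\simeq\bar A\gmod$.

\begin{thm}\label{thm:res}
The category $\bar\bO_\xi$ is Koszul if and only if, on each irreducible component of the integral root system, the weight $\xi$ is either regular or zero. In all other cases the Yoneda algebra of its simple modules is not generated by $\Ext^0$ and $\Ext^1$.
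\end{thm}

In particular, the only integral weights for which $\bar\bO_\xi$ is Koszul are the regular ones and $\xi=0$.

\begin{proof}
All the variables in $\mathbf z$ have Kazhdan degree two if and only if $e$ centralizes $\h_n$ for each $n\ne0$. A simple factor of $\h$ which is not contained in $\h_0$ is generated by its intersections with these spaces. So the condition means that the component of $e$ in each such factor is zero. This is the condition in the theorem.

Recall that $\mathbf z$ is a central regular sequence in the Koszul algebra $A$. If all its terms have Koszul degree two, then the change of rings spectral sequence shows that $\Ext_{\bar A}(A^0,A^0)$ is, as a bigraded space, a subquotient of the tensor product of $E(A)$ and of a polynomial ring on generators of bidegree $(2,2)$. So it is concentrated on the diagonal, and $\bar A$ is Koszul.

Otherwise, let $K=(\mathbf z)\subset A$. We have a homogeneous exact sequence
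$$\Tor_2^{\bar A}(A^0,A^0)\to K/(A^{>0}K+KA^{>0})\to\Tor_1^A(A^0,A^0).$$
The middle term is the tensor product of $A^0$ and of the span of $\mathbf z$, because the sequence is central and regular. So it is non-zero in some Koszul degree $>2$. The last term lies in Koszul degree one. Hence $\Ext^2_{\bar A}(A^0,A^0)$ has a class of Koszul degree $>2$. Since $\bar A$ is generated in Koszul degrees $0$ and $1$, this class is not a sum of products of classes in $\Ext^1$.
\end{proof}

\end{document}
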